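\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title[W$^*$-superrigidity of Bestvina--Brady groups]
{Von Neumann Algebras of Bestvina--Brady Groups:\\
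W$^*$-Superrigidity, Genericity, and Finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finite graph, and let $H_\Gamma$ be the kernel of the map
from its right-angled Artin group to $\Z$ that sends each vertex to $1$.
Under two explicit conditions on $\Gamma$, we prove that $H_\Gamma$ is
W$^*$-superrigid: every isomorphism between $L(H_\Gamma)$ and a group von
Neumann algebra comes, up to unitary conjugacy, from a group isomorphism and
a character. No nontrivial right-angled Artin group has this property.

The conditions hold for almost every graph and for the icosahedron, and they
are compatible with every finite connected homotopy type of the flag complex.
We obtain W$^*$-superrigid subgroups of $\mathrm{SL}_N(\Z)$ with the Haagerup
property that are of type $F$, of type $F_n$ but not $F_{n+1}$ for any
$n\geq1$, or of type $FP$ but not finitely presented.
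\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Bestvina--Brady groups and their von Neumann algebras}

Let $\Gamma$ be a finite simple graph with vertex set $V$, and put
\[
 A_\Gamma=\langle V\mid xy=yx\text{ for adjacent }x,y\rangle,
 \qquad
 H_\Gamma=\ker(A_\Gamma\to\Z,\ x\mapsto1).
\]
These are the right-angled Artin group and the Bestvina--Brady group of
$\Gamma$~\cite{BB}. A countable group $G$ is \emph{W$^*$-superrigid} if
$L(\Lambda)\cong L(G)$ implies $\Lambda\cong G$ for every countable group
$\Lambda$, where $L(G)$ is the group von Neumann algebra. Deciding which
groups have this property is a central problem in the classification of
II$_1$ factors.

A nontrivial right-angled Artin group is never W$^*$-superrigid. Its von
Neumann algebra is a graph product of copies of $L(\Z)$~\cite{CF}, so it does
not change when the vertex groups are replaced by $\Z\times\Z/2\Z$. This
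leaves open whether an infinite subgroup of a right-angled Artin group can be
W$^*$-superrigid, and in particular what $L(H_\Gamma)$ remembers about
$H_\Gamma$. We show that for almost every graph it remembers everything.

\subsection{The superrigidity theorem}

Write $\lk(x)$ for the set of neighbors of $x$, put $\st(x)=\lk(x)\cup\{x\}$,
and regard edges as two-element subsets of $V$. A \emph{common link} is a set
$\lk(a)\cap\lk(b)$ with $a,b$ distinct and nonadjacent. It is \emph{maximal}
if no other common link properly contains it.

\begin{definition}
A finite connected graph with at least three vertices is \emph{taut} if
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item every edge is an intersection of maximal common links;
\item for every vertex $x$, the subgraphs induced on $\lk(x)$ and on
 $V\setminus\st(x)$ are connected.
\end{enumerate}
\end{definition}

Let $u_h\in L(H_\Gamma)$ and $v_s\in L(\Lambda)$ denote the canonical
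unitaries.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be taut, let $\Lambda$ be a countable group, let
$p\in L(H_\Gamma)$ be a nonzero projection, and let
$\theta:L(\Lambda)\to pL(H_\Gamma)p$ be a $*$-isomorphism. Then $p=1$, and
there are an isomorphism $\delta:\Lambda\to H_\Gamma$, a character
$\gamma:\Lambda\to\T$, and a unitary $w\in L(H_\Gamma)$ such that
\[
 \theta(v_s)=\gamma(s)\,w^*u_{\delta(s)}w\qquad(s\in\Lambda).
\]
In particular, $H_\Gamma$ is W$^*$-superrigid.
\end{theorem}

\begin{corollary}\label{cor:symmetry}
If $\Gamma$ is taut, then $L(H_\Gamma)$ is a \textup{II}$_1$ factor with
trivial fundamental group, and
$\Out(L(H_\Gamma))\cong\operatorname{Hom}(H_\Gamma,\T)\rtimes\Out(H_\Gamma)$.
\end{corollary}

Some hypothesis on $\Gamma$ is needed, since the Bestvina--Brady group of a
cone is a right-angled Artin group. We do not claim that tautness is
necessary, and we do not treat isomorphisms of $L(\Lambda)$ with
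amplifications $L(H_\Gamma)^t$ for $t>1$.

\subsection{Examples and finiteness properties}

\begin{theorem}\label{thm:examples}
\leavevmode
\begin{enumerate}
\item The proportion of graphs on $\{1,\dots,n\}$ that are taut tends to $1$
 as $n\to\infty$.
\item Consider a flag triangulation of a closed connected manifold of
 dimension at least two. If its one-skeleton has no induced four-cycle, then
 the one-skeleton is taut.
\item Every finite connected simplicial complex is homotopy equivalent to the
 flag complex of a taut graph. This graph can be chosen to contain any
 prescribed finite graph as an induced subgraph.
\end{enumerate}
\end{theorem}

For example, the icosahedron gives a finitely presented W$^*$-superrigid
group on eleven generators.

\begin{corollary}\label{cor:finiteness}
Among the W$^*$-superrigid Bestvina--Brady groups there are groups of type
$F$, groups of type $F_n$ but not $F_{n+1}$ for every $n\geq1$, and groups of
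type $FP$ that are not finitely presented. Every right-angled Artin group is
a retract of a W$^*$-superrigid Bestvina--Brady group of type $F$.
\end{corollary}

As subgroups of right-angled Artin groups, all these groups are torsion-free,
embed in some $\mathrm{SL}_N(\Z)$~\cite{HW}, and have the Haagerup
property~\cite{NR}.

\subsection{Ideas of the proof}

An \emph{edge group of type $\{x,y\}$} is a conjugate of
$\langle xy^{-1}\rangle$, where $\{x,y\}$ is an edge. The argument follows
these cyclic subgroups through three stages.

\paragraph{The matching part.}
The groups $H_\Gamma$ and $\Lambda$ act on one Hilbert space by commuting
representations. A spectral gap estimate shows that their maximal subgroups
with nonamenable centralizer correspond. By (T1), edge groups are
intersections of such subgroups. We obtain projections $q(E,\Sigma)$, indexed
by the edge groups $E$ and by certain subgroups $\Sigma\leq\Lambda$, whose
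rows and columns are partitions of unity.

\paragraph{The type part.}
A priori, one $\Sigma$ may be matched with edge groups of several types. To
exclude this, we study the spectral multiplicity function of a maximal
abelian subgroup generated by edge groups. For a triangle $\{x,y,y'\}$ we
have
\begin{equation}\label{eq:triangle}
 (xy'^{-1})^n=(xy^{-1})^n(yy'^{-1})^n\qquad(n\in\Z).
\end{equation}
For large $|n|$, these relations force the Fourier coefficients of the
multiplicity function to vanish. The function is then continuous and
integer-valued on a torus, hence constant, and a dimension count leaves room
for only one type.

\paragraph{The global part.}
Condition (T2) and the Helly property in $A_\Gamma$ combine the projections
into a single one of rank one. Its range is spanned by the unitary $w$. The
triangles then force the two families of canonical unitaries to agree up to
scalars.

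\subsection{Previous work and outline}

The first W$^*$-superrigid groups with infinite conjugacy classes were the
generalized wreath products of Ioana--Popa--Vaes~\cite{IPV}. Later examples
include left-right wreath products~\cite{BV}, amalgams~\cite{CI}, wreath-like
products~\cite{CIOS}, and certain graph products of groups with property
(T)~\cite{CDD}. The idea of rigidifying an abelian base by passing to an
augmentation kernel appears in~\cite[Theorem~B]{BV}. Horbez--Ioana~\cite{HI}
proved that transvection-free right-angled Artin groups are distinguished
from one another by their von Neumann algebras; see~\cite{HH} for measure
equivalence.

The closest result is that of Chifan--Flood--Suzuki~\cite{CFS}, who prove
W$^*$-superrigidity for mapping class groups of closed surfaces of genus at
least three and for central quotients of braid groups and pure braid groups
on at least five strands. Following Kida~\cite{Kida}, they use a matrix of
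projections indexed by curves, with rows and columns that are partitions of
unity. Our matrix plays the same role. They make rows commute by means of the
Farey graph and conclude with the height theorem of~\cite{IPV}. We use
neither, and we need no rigidity of the graph of edge groups. To our
knowledge, no infinite subgroup of a right-angled Artin group was previously
known to be W$^*$-superrigid. Nor was any group of type $F_n$ but not
$F_{n+1}$ with $n\geq2$.

Several techniques are borrowed. The projections of
Section~\ref{sec:projections} package Popa's intertwining theory~\cite{Popa}
as in~\cite[Section~4]{HPV}, and the estimate behind Lemma~\ref{lem:product}
also appears in~\cite[Lemma~2.3]{CFS}. Section~\ref{sec:centralizers} uses
Ozawa's bi-exactness method~\cite[Chapter~15]{BO}, combined with weak
amenability as in~\cite{PV}. Relative bi-exactness of graph products, for
other families of subgroups, is proved in~\cite{Oyakawa,Hoshino}. That
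section also uses the comultiplication of~\cite{IPV} and Ioana's ultrapower
argument~\cite{Ioana}, \cite[Theorem~4.1]{DHI}. The
relations~\eqref{eq:triangle} belong to the Dicks--Leary
presentation~\cite{DL}. Lei~\cite{Lei} uses such relations with unbounded
exponent, followed by gluing along the graph, to extend IA automorphisms of
$H_\Gamma$ to $A_\Gamma$. We apply unbounded exponents to Fourier
coefficients rather than to words.

Sections~\ref{sec:prelim} and~\ref{sec:projections} set up the tools.
Sections~\ref{sec:centralizers} and~\ref{sec:matching} construct the
matching, and Section~\ref{sec:types} shows that it preserves types.
Section~\ref{sec:global} proves Theorem~\ref{thm:main}, and
Section~\ref{sec:examples} constructs the examples.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section~\ref{sec:global}, we fix the data of
Theorem~\ref{thm:main} and write $A=A_\Gamma$, $H=H_\Gamma$, and $M=L(H)$.
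For subgroups of one group, $K_1\lesssim K_2$ means that $K_1\cap K_2$ has
finite index in $K_1$. They are \emph{commensurable} if also
$K_2\lesssim K_1$.

\subsection{Parabolic subgroups and edge groups}

For $S\subseteq V$, put $A_S=\langle S\rangle$, $H_S=H\cap A_S$, and
$S^\perp=\bigcap_{x\in S}\lk(x)$. We use three standard facts.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item One has $A_S\cap A_{S'}=A_{S\cap S'}$. A conjugate of $A_S$ meets a
 conjugate of $A_{S'}$ in a conjugate of some $A_{S''}$ with
 $S''\subseteq S\cap S'$. If $S''=S$, the intersection is the whole first
 group~\cite[Section~3]{AM}.
\item If $\sigma$ is a clique and all $n_x\neq0$, the centralizer of
 $\prod_{x\in\sigma}x^{n_x}$ in $A$ is generated by
 $\bigcap_{x\in\sigma}\st(x)$~\cite{Servatius}.
\item The Cayley graph of $A$ is the one-skeleton of a CAT(0) cube complex,
 and the cosets $gA_S$ are convex. Hence finitely many such cosets that meet
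 pairwise have a common point.
\end{enumerate}

For $S\neq\varnothing$, the image of $H_S$ in the abelianization of $A$ has
rank $|S|-1$. Thus (P1) gives, for $|S|\geq2$ and $g\in A$,
\begin{equation}\label{eq:virtual}
 gH_Sg^{-1}\lesssim H_{S'}
 \quad\Longrightarrow\quad
 S\subseteq S'\text{ and }gH_Sg^{-1}\leq H_{S'},
\end{equation}
with equality of the two groups if $S=S'$.

Orient each edge $e=\{x,y\}$ and put $d_e=xy^{-1}$, so that
$H_e=\langle d_e\rangle$. These elements generate $H$~\cite{DL}. Let $X$ be
the set of edge groups. By abelianization, each $E\in X$ has a unique type
$e$ and a unique generator $d_E$ conjugate to $d_e$. Distinct edge groups are
not commensurable, by~\eqref{eq:virtual}. The normalizer $N(E)$ of $E$ in $H$
equals its centralizer. Write $E\sim E'$ if $E$ and $E'$ commute; by (P2),
this is equivalent to $E'\lesssim N(E)$. We regard $X$ as a graph with this
adjacency.

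\begin{lemma}\label{lem:cliques}
Any finite family of pairwise commuting edge groups is conjugate, by one
element of $H$, to a family of groups $H_e$ with all $e$ in one clique of
$\Gamma$.
\end{lemma}

\begin{proof}
By (P2), the element $d_e$ and the group $A_e$ have the same centralizer. So
the corresponding conjugates of vertices commute pairwise. Suppose that some
of them are already vertices, forming a clique $\sigma$. The next one,
$gxg^{-1}$, lies in the standard subgroup that centralizes $\sigma$.
Retracting onto this subgroup, we may assume that $g$ lies in it, and then
conjugate by $g^{-1}$. By induction, all of them become vertices.
Multiplying the conjugator by a power of one of these vertices puts it in $H$.
\end{proof}

\subsection{Consequences of tautness}

Call an edge \emph{remote from $x$} if it is not contained in $\st(x)$.

\begin{lemma}\label{lem:taut}
\leavevmode
\begin{enumerate}
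\item Every edge lies in a triangle. Every $E\in X$ is a finite intersection
 of groups $N(E')$ with $E'\sim E$.
\item If $y\neq x$, then $y$ has a neighbor outside $\st(x)$.
\item For any vertices $x,x'$, some edge is remote from both.
\item Every nontrivial conjugacy class of $H$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct nonadjacent $a,b$ we have $\lk(a)\cap\lk(b)=\st(a)\cap\st(b)$.
Hence (T1) gives, for every edge $e$,
\begin{equation}\label{eq:closed}
 e^\perp\neq\varnothing,\qquad\bigcap_{a\in e^\perp}\st(a)=e.
\end{equation}
By (P2), $H_e$ is the intersection of the groups $N(H_f)$, where $f$ runs
over the edges of the triangles containing $e$. This proves (i).

For (ii), choose an edge containing $y$ but not $x$ and
apply~\eqref{eq:closed}. Applying (ii) twice shows that at least two vertices
lie outside $\st(x)$. Choose one of them, $y\neq x'$, and a neighbor of $y$
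outside $\st(x')$. This gives the edge in (iii). Finally, an element with
finite conjugacy class commutes with a nonzero power of each $d_e$. It
therefore lies in every $A_{\st(x)}$. No vertex lies in every star, by (ii),
so the element is trivial.
\end{proof}

\subsection{The bimodule and its traces}

By Lemma~\ref{lem:taut}, $M$ is a II$_1$ factor; let $\tau$ be its trace.
Identify $L(\Lambda)$ with $pMp$ and put $t=\tau(p)\leq1$. The groups $H$ and
$\Lambda$ act on
\[
 \cH=L^2(M)p,\qquad h\cdot\xi=u_h\xi,\qquad s\cdot\xi=\xi v_s^*,
\]
and they generate each other's commutants. The von Neumann dimension of $\cH$
is $t$ over $H$ and $1/t$ over $\Lambda$. Conjugating $\theta$ by a unitary
of $M$ replaces $\cH$ by an isomorphic representation of $H\times\Lambda$.

For a subgroup $K$ of either group, let $\cR_K$ be its commutant on $\cH$.
Let $\Tr_K$ be the canonical faithful normal semifinite trace on $\cR_K$,
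whose value on a projection is the $L(K)$-dimension of its range. If
$K\leq K_1$ and $a\in\cR_K$ is positive, then
\begin{equation}\label{eq:induction}
 \Tr_K(a)=\Tr_{K_1}\Bigl(\sum_{k\in K_1/K}kak^{-1}\Bigr),
\end{equation}
with the sum taken in the extended positive cone. Indeed, embed $\cH$ in a
multiple of $\ell^2(K_1)$, and let $\omega_i$ be the projections to $\cH$ of
the copies of $\delta_1$. Both sides equal
$\sum_i\sum_{k\in K\backslash K_1}\langle ak\omega_i,k\omega_i\rangle$.

\subsection{External analytic results}

We use the following results as stated.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item Let $N$ be a separable tracial von Neumann algebra, let
 $B\subseteq rNr$ be a von Neumann subalgebra with unit $r\neq0$, and let
 $(B_i)$ be a countable family of von Neumann subalgebras of $N$. Suppose
 that $rL^2(N)$ contains no nonzero $B$-$B_i$-subbimodule of finite
 $B_i$-dimension, for any $i$. Then there are unitaries $b_n\in B$ with
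 $\|\mathbb E_{B_i}(ab_na')\|_2\to0$ for all $i$ and all $a,a'\in N$
 \cite[Theorem~2.1, Corollary~2.3]{Popa}, \cite[Remark~3.3]{Vaes}. Taking
 adjoints exchanges left and right.
\item There are finitely supported functions on $A$, and hence on $H$, that
 tend to $1$ pointwise and define normal completely contractive multipliers
 of the group von Neumann algebra~\cite{GH}.
\item A group is amenable if $\|\sum_{j=1}^k\lambda(s_j)\|=k$ for all finite
 families $(s_j)$ in it~\cite[Theorem~2.6.8]{BO}. A II$_1$ factor is
 injective if $\|\sum_{j=1}^kc_j\otimes\bar c_j\|_{\min}=k$ for all finite
 families $(c_j)$ of its unitaries~\cite{Connes}, \cite[Lemma~2.2]{Haagerup}.
\end{enumerate}

\section{Intertwining projections}\label{sec:projections}

Here the letters $K,K_i$ denote subgroups of one of $H$ and $\Lambda$, and
$\Sigma,\Sigma_i$ denote subgroups of the other. Every statement holds in
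both orders. Define
\[
 [\Sigma\prec K]=\bigvee\{z\in\cR_K\cap\cR_\Sigma:
 z\text{ a projection},\ \Tr_K(z)<\infty\}.
\]
This is the largest central projection of $\cR_K\cap\cR_\Sigma$ on which
$\Tr_K$ is semifinite. It is equivariant for conjugation by
$H\times\Lambda$. It dominates the left and right supports of every
$a\in\cR_K\cap\cR_\Sigma$ with $\Tr_K(a^*a)<\infty$.

\subsection{Intersections and products}

\begin{lemma}\label{lem:basic}
The projection $[\Sigma\prec K]$ increases with $K$, decreases with $\Sigma$,
and depends only on the two commensurability classes. If it is nonzero and
$K$ is finite, respectively amenable, then so is $\Sigma$.
\end{lemma}

\begin{proof}
Monotonicity in $\Sigma$ is clear, and monotonicity in $K$ follows
from~\eqref{eq:induction} by taking spectral projections. Passing to a
finite-index subgroup of $K$ multiplies the trace by the index. A projection
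of finite trace invariant under a finite-index subgroup of $\Sigma$ may be
replaced by the sum of its $\Sigma$-translates. This proves the first
assertion.

Let $z\neq0$ be as in the definition. If $K$ is finite, then $z\cH$ is a
finite-dimensional subrepresentation of a multiple of $\ell^2(\Sigma)$, so
$\Sigma$ is finite. If $K$ is amenable, then $z\cR_Kz$ is finite and
injective. It contains a copy of a nonzero direct summand of $L(\Sigma)$, so
$\Sigma$ is amenable.
\end{proof}

\begin{lemma}\label{lem:product}
For $i=1,2$, let $z_i\in\cR_{K_i}\cap\cR_\Sigma$ be a projection, and suppose
that $z_2\leq[\Sigma\prec K_2]$. Put $m=[\Sigma\prec K_1\cap K_2]$.
\begin{enumerate}
\item If $z_1\leq[\Sigma\prec K_1]$, then $z_2z_1=mz_2z_1m$, and $z_1$
 commutes with $[\Sigma\prec K_2]$. In particular,
 $[\Sigma\prec K_1][\Sigma\prec K_2]=m$.
\item If $z_1\leq[K_1\prec\Sigma]$ and $z_2z_1\neq0$, then $K_1\lesssim K_2$.
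\end{enumerate}
\end{lemma}

\begin{proof}
By semifiniteness, we may assume that $\Tr_{K_2}(z_2)<\infty$, that
$\Tr_{K_1}(z_1)<\infty$ in (i), and that $\Tr_\Sigma(z_1)<\infty$ in (ii).
Let $G\in\{H,\Lambda\}$ contain the $K_i$. By~\eqref{eq:induction}, the
positive operator $\sum_{g\in G/K_2}gz_2g^{-1}$ is integrable. Its spectral
projections $r_n$ for $[0,n]$ commute with $G\times\Sigma$ and increase to
$1$. The operator $a=z_2r_nz_1$ commutes with $(K_1\cap K_2)\times\Sigma$,
and
\begin{equation}\label{eq:bound}
 \sum_{k\in K_1/(K_1\cap K_2)}ka^*ak^{-1}\leq nz_1.
\end{equation}

In (i), applying $\Tr_{K_1}$ gives $\Tr_{K_1\cap K_2}(a^*a)<\infty$. Thus
$a=mam$, and we let $n\to\infty$. For $z_2=[\Sigma\prec K_2]\geq m$, the
resulting identity reads $z_2z_1=mz_1m$. This operator is self-adjoint, and
it equals $m$ when $z_1=[\Sigma\prec K_1]$.

In (ii), $a\neq0$ for large $n$. All summands in~\eqref{eq:bound} have the
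same positive trace $\Tr_\Sigma$, so there are only finitely many.
\end{proof}

\begin{lemma}\label{lem:join}
Suppose that $\Sigma=\Sigma_1\Sigma_2$. If a projection
$z\in\cR_K\cap\cR_\Sigma$ satisfies $z\leq[\Sigma_i\prec K]$ for $i=1,2$,
then $z\leq[\Sigma\prec K]$.
\end{lemma}

\begin{proof}
Suppose that $r=z(1-[\Sigma\prec K])\neq0$. By semifiniteness, there are
projections $z_i\leq r$ of finite trace in $\cR_K\cap\cR_{\Sigma_i}$ with
$\Tr_K(z_1z_2)>0$. Since $\Sigma=\Sigma_1\Sigma_2$, we have
$\Tr_K(z_1sz_2s^{-1})=\Tr_K(z_1z_2)$ for all $s\in\Sigma$. Hence the element
of least norm in the $L^2$-closed convex hull of the operators $sz_2s^{-1}$
is nonzero. It commutes with $K\times\Sigma$ and is supported under $r$. This
contradicts $r[\Sigma\prec K]=0$.
\end{proof}

\subsection{Matched families}

The projections $[K\prec\Sigma]$ and $[\Sigma\prec K]$ are central in the
same algebra. Put
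\[
 q(K,\Sigma)=[K\prec\Sigma]\,[\Sigma\prec K].
\]

\begin{corollary}\label{cor:q}
Let $q_i=q(K_i,\Sigma_i)$ for $i=1,2$.
\begin{enumerate}
\item If $q_1\neq0$, then $K_1$ is finite, respectively amenable, if and only
 if $\Sigma_1$ is.
\item If $q_1q_2\neq0$, then $K_1\lesssim K_2$ if and only if
 $\Sigma_1\lesssim\Sigma_2$.
\item The range of $q_1q_2$ lies in that of
 $q(K_1\cap K_2,\Sigma_1\cap\Sigma_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:basic}. If $\Sigma_1\lesssim\Sigma_2$,
then $q_1\leq[K_1\prec\Sigma_2]$ and $q_2\leq[\Sigma_2\prec K_2]$. Applying
Lemma~\ref{lem:product}(ii) to the two larger projections gives one direction
of (ii), and the other is symmetric. For (iii), apply
Lemma~\ref{lem:product}(i) with $\Sigma=\Sigma_1\cap\Sigma_2$, and then with
the two sides exchanged.
\end{proof}

Consider a family of commensurability classes in $H$ and a family in
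$\Lambda$. By (ii), each row and each column of the matrix $(q(K,\Sigma))$
consists of orthogonal projections. We call the families \emph{matched} if
every row and every column has sum $1$.

\section{Subgroups with nonamenable centralizer}\label{sec:centralizers}

Let $\cK$ be the set of conjugates of the groups $H_T$, where $T$ is a
maximal common link. If $T=\lk(a)\cap\lk(b)$, then $H_T$ commutes with the
nonabelian free group $H_{\{a,b\}}$. Let $\cS$ be the set of subgroups of
$\Lambda$ whose centralizer is nonamenable.

\begin{theorem}\label{thm:cover}
\leavevmode
\begin{enumerate}
\item For every $\Sigma\in\cS$, one has $\bigvee_{K\in\cK}[\Sigma\prec K]=1$.
\item For every $K\in\cK$, one has $\bigvee_{\Sigma\in\cS}[K\prec\Sigma]=1$.
\end{enumerate}
\end{theorem}

We prove this after three preparatory steps.

\subsection{Measures on walls}

\begin{lemma}\label{lem:walls}
There is a countable $H$-set $Y$ with the following property. Let
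$Y_0\subseteq Y$ be the set of points with abelian stabilizer. For every
finite $F\subseteq H$ and every $\varepsilon>0$, there are a map
$\mu:H\to\operatorname{Prob}(Y)$ and a finite union $Z$ of right cosets of
members of $\cK$ such that
\begin{align*}
 \|\mu(hgh')-h\mu(g)\|_1&\leq\varepsilon&&(g\in H,\ h,h'\in F),\\
 \mu(g)(Y_0)&\geq1-\varepsilon&&(g\in H\setminus Z).
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal W_x$ be the set of hyperplanes labeled $x$ in the cube complex
of (P3). They are pairwise disjoint, and their stabilizers in $A$ are the
conjugates of $A_{\lk(x)}$. Put
$Y=\prod_{x\in V}(\mathcal W_x\sqcup\{*\})$.

Let $d(g,W)$ be the word distance from $g\in A$ to the half-space of $W$ not
containing $g$. The \emph{depth} of $W$ for a pair $(g_0,g_1)$ is
$\min_id(g_i,W)$ if $W$ separates the pair, and zero otherwise. Moving one
$g_i$ along an edge changes each depth by at most one. Let $m_x(g)$ be the
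number of members of $\mathcal W_x$ separating $1$ from $g$, and let $D_x(g)$
be the sum of their depths. These hyperplanes are nested, so
$D_x(g)\geq m_x(g)^2/4$.

Fix $R\geq1$. Give $*$ weight $R$, and give each $W\in\mathcal W_x$ its depth
for $(1,g)$. Let $\mu_x(g)$ be the normalized measure, and put
$\mu(g)=\prod_x\mu_x(g)$. The measure $h\mu_x(g)$ is obtained in the same way
from the pair $(h,hg)$. With $c=|h|+|h'|$ and $m=m_x(g)$, at most $m+c$
weights change on passing to the pair $(1,hgh')$, each by at most $c$. Hence
\[
 \|\mu_x(hgh')-h\mu_x(g)\|_1
 \leq\frac{2c(m+c)}{R+m^2/4}
 \leq\frac{2c}{\sqrt R}+\frac{2c^2}{R}.
\]
This proves the first inequality for large $R$. Assume also that
$|V|/R\leq\varepsilon$.

Put $S=\{x:D_x(g)>R^2\}$. With $\mu(g)$-probability at least
$1-\varepsilon$, all coordinates indexed by $S$ are hyperplanes. By (P1), the
stabilizer of such a point lies in a conjugate of $A_{S^\perp}$. The second
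inequality therefore holds if $S^\perp$ is a clique, possibly empty.

Otherwise $S$ lies in a maximal common link $T$. Call a separating hyperplane
\emph{bad} if its label is not in $T$. For the pair $(1,g)$ there are at most
$|V|R^2$ bad hyperplanes, each of depth at most $R^2$. Choose one, and move
the endpoint nearer to it to the closest vertex of the opposite half-space.
That vertex lies on a geodesic between the endpoints. So the move removes a
bad hyperplane, creates none, and at most doubles the bound on their depths.
After at most $|V|R^2$ moves, none is left. Thus $g\in g_1A_Tg_2$, where
$|g_1|$ and $|g_2|$ are bounded in terms of $R$ and $|V|$. Each set
$g_1A_Tg_2\cap H$ is empty or a right coset of $g_1H_Tg_1^{-1}$. Let $Z$ be
the union of these finitely many sets.
\end{proof}

\subsection{A spectral gap estimate}

Let $B$ be a tracial von Neumann algebra, and put $\widetilde M=B\vt M$. For
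$Z\subseteq H$, let $P_Z$ be the projection of $L^2(\widetilde M)$ onto
$L^2(B)\otimes\ell^2(Z)$. A tuple $c=(c_1,\dots,c_k)$ in $\widetilde M$ acts
on any $\widetilde M$-bimodule by $T_c\xi=\sum_jc_j\xi c_j^*$. Let
$\kappa(c)$ be the norm of $T_c$ on
\[
 L^2(\widetilde M)\otimes_BL^2(\widetilde M)
 =L^2(B)\otimes L^2(M)\otimes L^2(M).
\]

\begin{proposition}\label{prop:gap}
Let $(b_n)$ be a norm-bounded sequence in $\widetilde M$ such that
$\|P_{Kg}b_n\|_2\to0$ for all $K\in\cK$ and $g\in H$. Then, for every tuple
$c$,
\[
 \limsup_n\|T_cb_n\|_2\leq\kappa(c)\sup_n\|b_n\|_2.
\]
\end{proposition}

\begin{proof}
We may assume that $\sup_n\|b_n\|_2=1$. Suppose first that each $c_j$ is a
finite sum of elements $a\otimes u_h$. For an $H$-set $Y'$, make
$L^2(\widetilde M)\otimes\ell^2(Y')$ a bimodule by letting $H$ act diagonally
on the left, while the left action of $B$ and the right action of
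$\widetilde M$ use the first factor only. For $Y'=H$, this is the bimodule
defining $\kappa$. Since $\ell^2(Y_0)$ is weakly contained in $\ell^2(H)$,
the norm of $T_c$ for $Y'=Y_0$ is at most $\kappa(c)$.

Apply Lemma~\ref{lem:walls} to a symmetric set $F$ containing the supports of
the $c_j$, and define an isometry
\[
 \iota:L^2(\widetilde M)\to L^2(\widetilde M)\otimes\ell^2(Y),
 \qquad
 \iota(a\otimes u_g)=a\otimes u_g\otimes\mu(g)^{1/2}.
\]
The first inequality of that lemma gives
$\|\iota T_c-T_c\iota\|\leq C\sqrt\varepsilon$, with $C$ depending only on
$c$. By the second, the component of $\iota b_n$ over $Y\setminus Y_0$ has
squared norm at most $\varepsilon+\|P_Zb_n\|_2^2$. Therefore
\[
 \limsup_n\|T_cb_n\|_2
 \leq\kappa(c)+\Bigl(C+\sum_j\|c_j\|^2\Bigr)\sqrt\varepsilon,
\]
and we let $\varepsilon\to0$.

In general, let $\psi_i$ be the multipliers from (A2), and put
$c^i_j=(\mathrm{id}\otimes\psi_i)(c_j)$. The operator defining $\kappa(c)$
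belongs to $\mathbb B(L^2(B))\vt M\vt\overline M$. The operator defining
$\kappa(c^i)$ is its image under the normal contraction
$\mathrm{id}\otimes\psi_i\otimes\overline{\psi_i}$. Thus
$\kappa(c^i)\leq\kappa(c)$. The $c_j^i$ are bounded and converge to $c_j$ in
$\|\cdot\|_2$. Since $(b_n)$ is norm-bounded, $T_{c^i}b_n\to T_cb_n$ in
$\|\cdot\|_2$ uniformly in $n$. The result follows from the first case.
\end{proof}

\subsection{Centralizers in the unknown group}

\begin{lemma}\label{lem:ultra}
Let $K\in\cK$, $g\in H$, and $\varepsilon>0$. The set
$\{s\in\Lambda:\|P_{Kg}v_s\|_2\geq\varepsilon\}$ is covered by finitely many
right cosets of members of $\cS$.
\end{lemma}

\begin{proof}
Otherwise some ultrafilter $\omega$ on $\Lambda$ contains this set and no
such coset. Let $\Lambda_0$ be the subgroup of those $r\in\Lambda$ for which
$s\mapsto s^{-1}rs$ has a constant value $\beta(r)$ on a member of $\omega$.
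For every finitely generated $\Omega\leq\Lambda_0$, the ultrafilter contains
a right coset of $C_\Lambda(\Omega)$. Thus $C_\Lambda(\Omega)\notin\cS$, so
$\Omega$ is amenable. It follows that $\Lambda_0$ is amenable.

In the Hilbert space ultrapower of $L^2(M)$ along $\omega$, put
$\eta=(v_s)_s$ and $\xi=(P_{Kg}v_s)_s$. Let $\mathcal L$ be the closed span
of $M\eta M$. The injective homomorphism $\beta$ extends to $L(\Lambda_0)$,
and
\[
 \langle a\eta a',\eta\rangle
 =\tau\bigl(\beta(\mathbb E_{L(\Lambda_0)}(pap))\,a'\bigr)
 \qquad(a,a'\in M).
\]
Indeed, both sides depend only on $pap$ and $pa'p$, are separately
$\|\cdot\|_2$-continuous, and agree on the canonical unitaries of $\Lambda$.
Hence $\mathcal L\cong L^2(M)p\otimes_{L(\Lambda_0)}pL^2(M)$, where
$L(\Lambda_0)$ acts on the second factor through $\beta$. Since
$L(\Lambda_0)$ is injective, $\mathcal L$ is weakly contained in the coarse
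$M$-bimodule.

The representation $h\mapsto u_h(\,\cdot\,)u_{g^{-1}hg}^*$ of $C_H(K)$ on
$\mathcal L$ is therefore weakly contained in the regular representation. It
fixes the projection of $\xi$ to $\mathcal L$, which is nonzero because
$\langle\xi,\eta\rangle\geq\varepsilon^2$. This contradicts the
nonamenability of $C_H(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
(i) The complement of the supremum commutes with $H$, $\Sigma$, and
$C_\Lambda(\Sigma)$. It is thus right multiplication by a projection
$r\in pMp$ that commutes with $L(\Sigma)$ and $L(C_\Lambda(\Sigma))$. Suppose
that $r\neq0$. By (A1), there are unitaries $b_n\in L(\Sigma)r$ satisfying
the hypothesis of Proposition~\ref{prop:gap} with $B=\mathbb C$. Take
$c_j=v_{s_j}$ with $s_1,\dots,s_k\in C_\Lambda(\Sigma)$. Then $T_cb_n=kb_n$,
so $k\leq\kappa(c)=\|\sum_j\lambda(s_j)\|$. By (A3), this contradicts
$\Sigma\in\cS$.

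(ii) By equivariance, we may take $K=H_T$ with $T=\lk(a)\cap\lk(b)$. The
algebra $M_0=L(H_{\{a,b\}})$ is a noninjective II$_1$ factor commuting with
$L(K)$. After conjugating $\theta$, we may assume that $p\in M_0$. The
complement of the supremum commutes with $\Lambda$, so it is left
multiplication by a projection $r\in M$. This projection commutes with $L(K)$
and $M_0$. Suppose that $r\neq0$. Then $rp\neq0$, since $M_0$ is a factor.

Apply Lemma~\ref{lem:ultra} to all $K'\in\cK$, all $g\in H$, and all rational
$\varepsilon>0$. This gives countably many cosets in $\Lambda$. By (A1) in
$pMp$, there are unitaries $b_n=\sum_s\widehat b_n(s)v_s$ in $L(K)rp$ whose
Fourier mass on each of these cosets tends to zero. Take $B=L(\Lambda)$, and
define $\Delta:L(\Lambda)\to B\vt pMp$ by $\Delta(v_s)=v_s\otimes v_s$. Then
$\|\Delta(b_n)\|_2$ is a positive constant, while
\[
 \|P_{K'g}\Delta(b_n)\|_2^2
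 =\sum_s|\widehat b_n(s)|^2\,\|P_{K'g}v_s\|_2^2\longrightarrow0.
\]

Let $c_1,\dots,c_k$ be unitaries in $pM_0p$. They commute with the $b_n$, so
Proposition~\ref{prop:gap} gives $k\leq\kappa(\Delta(c))$. By Fell
absorption, the $L(\Lambda)$-bimodule
$\ell^2(\Lambda)\otimes pL^2(M)\otimes L^2(M)p$, with both actions given by
$\Delta$, is a multiple of the coarse bimodule. Hence
$\kappa(\Delta(c))=\|\sum_jc_j\otimes\bar c_j\|_{\min}$. By (A3), the factor
$pM_0p$ is injective, a contradiction.
\end{proof}

\section{The matching of edge groups}\label{sec:matching}

\subsection{Construction of the matching}

\begin{proposition}\label{prop:matching}
The set $X$ is matched with a $\Lambda$-invariant set $X'$ of
commensurability classes of subgroups of $\Lambda$. Distinct members of $X'$
are incomparable under $\lesssim$.
\end{proposition}

\begin{proof}
We first match the set $\cK_0$ of nontrivial members of $\cK$. By maximality
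and~\eqref{eq:virtual}, if $K\in\cK_0$, $K_1\in\cK$, and $K\lesssim K_1$,
then $K=K_1$. Let $\Sigma\in\cS$. By Lemma~\ref{lem:product}(ii),
$[K\prec\Sigma]$ is orthogonal to $[\Sigma\prec K_1]$ whenever $K_1\neq K$.
The projections $[\Sigma\prec K_1]$, for $K_1\in\cK$, commute and have
supremum $1$. Hence
\begin{equation}\label{eq:oneway}
 [K\prec\Sigma]=q(K,\Sigma)\qquad(K\in\cK_0,\ \Sigma\in\cS).
\end{equation}
Let $\cK'$ consist of the classes of those $\Sigma\in\cS$ for which one of
these projections is nonzero. Every row has sum $1$, by
Theorem~\ref{thm:cover}(ii).

Fix $\Sigma\in\cK'$, say $q(K_0,\Sigma)\neq0$. If
$\Sigma\lesssim\Sigma_1\in\cS$, then~\eqref{eq:oneway} gives
$q(K_0,\Sigma)\leq q(K_0,\Sigma_1)$, so $\Sigma$ and $\Sigma_1$ are
commensurable. By Lemma~\ref{lem:product}(ii), for each $K\in\cK_0$ the
projection $[\Sigma\prec K]$ is therefore orthogonal to every entry of row
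$K$ other than $q(K,\Sigma)$. Thus $[\Sigma\prec K]=q(K,\Sigma)$. Moreover,
$[\Sigma\prec\{1\}]=0$ because $\Sigma$ is infinite. So every column has sum
$1$, by Theorem~\ref{thm:cover}(i).

Next, let $\mathcal P$ and $\mathcal P'$ consist of the classes of finite
intersections of members of $\cK_0$ and of $\cK'$, respectively. Multiplying
finitely many rows, or finitely many columns, and applying
Corollary~\ref{cor:q}(iii) shows that $\mathcal P$ and $\mathcal P'$ are
matched.

Finally, in each of these families consider the amenable members that are
minimal among the infinite members. Suppose that $q(P,\Sigma)\neq0$ and that
$\Sigma_1\in\mathcal P'$ is infinite and strictly below $\Sigma$. Some
$P_1\in\mathcal P$ satisfies $q(P_1,\Sigma_1)q(P,\Sigma)\neq0$. By
Corollary~\ref{cor:q}, it is infinite and strictly below $P$. The same holds
with the sides exchanged, and amenability is also preserved. Hence the two
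subfamilies are matched. Let $X'$ be the one in $\mathcal P'$.

By (T1), every edge group belongs to $\mathcal P$. By (P1), an infinite
amenable member of $\mathcal P$ is conjugate to some $H_S$, where $S$ must be
a clique with at least two vertices. It therefore contains an edge group. So
the subfamily in $\mathcal P$ is exactly $X$.
\end{proof}

\subsection{Adjacency}

For $\Sigma\in X'$, let $N(\Sigma)\leq\Lambda$ be the stabilizer of this
class. Write $\Sigma_1\sim\Sigma_2$ if $\Sigma_2\lesssim N(\Sigma_1)$. The
projection $q(E,\Sigma)$ commutes with $N(E)\times N(\Sigma)$. Its translates
over $H/N(E)$ are orthogonal, and so are its translates over
$\Lambda/N(\Sigma)$. By~\eqref{eq:induction},
\begin{equation}\label{eq:finite}
 \Tr_{N(E)}(q(E,\Sigma))<\infty,\qquad
 \Tr_{N(\Sigma)}(q(E,\Sigma))<\infty.
\end{equation}

\begin{proposition}\label{prop:adjacency}
Let $q_i=q(E_i,\Sigma_i)$, with $E_i\in X$ and $\Sigma_i\in X'$.
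\begin{enumerate}
\item If $q_1q_2\neq0$, then $E_1\sim E_2$ if and only if
 $\Sigma_1\sim\Sigma_2$.
\item If $E_1\sim E_2$ or $\Sigma_1\sim\Sigma_2$, then $q_1$ and $q_2$
 commute.
\end{enumerate}
In particular, $\sim$ is symmetric and makes $X'$ a graph.
\end{proposition}

\begin{proof}
If $E_2\leq N(E_1)$, then~\eqref{eq:finite} gives
$q_1\leq[E_2\prec N(\Sigma_1)]$. Also $q_2\leq[\Sigma_2\prec E_2]$. If
$q_1q_2\neq0$, Lemma~\ref{lem:product}(ii) gives
$\Sigma_2\lesssim N(\Sigma_1)$. The converse is symmetric, proving (i). For
any $\Sigma_1,\Sigma_2$, some product $q_1q_2$ is nonzero, so $\sim$ is
symmetric on $X'$.

By (i), it suffices to prove (ii) when $E_1\sim E_2$. Then $q_1$ commutes
with $[E_2\prec\Sigma_2]$, by Lemma~\ref{lem:product}(i). By
Lemma~\ref{lem:product}(ii) and incomparability, the latter projection is
orthogonal to $q(E_2,\Sigma)$ for every $\Sigma\neq\Sigma_2$ in $X'$. It
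therefore equals $q_2$.
\end{proof}

\subsection{Canonical representatives}

For $\Sigma\in X'$ and an edge $e$, define
\[
 \Phi_\Sigma=\bigcap_{\Sigma'\sim\Sigma}N(\Sigma'),\qquad
 U_\Sigma=\sum_{E\in X}d_E\,q(E,\Sigma),\qquad
 \pi_\Sigma^e=\sum_{E\text{ of type }e}q(E,\Sigma).
\]
The intersection includes $\Sigma'=\Sigma$, and $\Phi_\Sigma$ is normal in
$N(\Sigma)$. The operator $U_\Sigma$ is unitary. For $\Phi\leq\Lambda$, write
$\Phi''$ for the von Neumann algebra that it generates on $\cH$.

\begin{lemma}\label{lem:Phi}
The operators $U_\Sigma$ and $\pi_\Sigma^e$ belong to $\Phi_\Sigma''$, and
$q(E,\Sigma)\leq q(E,\Phi_\Sigma)$ for every $E\in X$.
\end{lemma}

\begin{proof}
These operators commute with $H$, so they belong to
$\Lambda''\cong L(\Lambda)$. They also commute with $N(\Sigma)$. Hence each
$s$ in their Fourier support centralizes a finite-index subgroup of
$N(\Sigma)$. Such an $s$ fixes every class $\Sigma'\lesssim N(\Sigma)$, so
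$s\in\Phi_\Sigma$.

On the range of $q(E,\Sigma)$, the element $d_E$ acts as
$U_\Sigma\in\Phi_\Sigma''$. Every cyclic $\Phi_\Sigma$-subspace of this range
is thus $E$-invariant, and it has $\Phi_\Sigma$-dimension at most one. This
gives $q(E,\Sigma)\leq[E\prec\Phi_\Sigma]$. For $E'\sim E$,
Proposition~\ref{prop:adjacency} and~\eqref{eq:finite} give
\[
 q(E,\Sigma)\leq\sum_{\Sigma'\sim\Sigma}q(E',\Sigma')
 \leq[\Phi_\Sigma\prec N(E')].
\]
Lemmas~\ref{lem:taut}(i) and~\ref{lem:product}(i) now give
$q(E,\Sigma)\leq[\Phi_\Sigma\prec E]$.
\end{proof}

\section{Preservation of types}\label{sec:types}

\begin{theorem}\label{thm:types}
One has $t=1$. For every $\Sigma\in X'$ there is an edge $e$, called the type
of $\Sigma$, such that $\pi_\Sigma^e=1$.
\end{theorem}

\subsection{Maximal cliques}

Let $I$ be a finite clique of $X'$. For a family $\mathbf E=(E_i)_{i\in I}$
in $X$, put $q(\mathbf E)=\prod_{i\in I}q(E_i,i)$. By
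Proposition~\ref{prop:adjacency}, these are orthogonal projections with sum
$1$. Call $\mathbf E$ \emph{active} if $q(\mathbf E)\neq0$. The members of an
active family are distinct and commute, so Lemma~\ref{lem:cliques} bounds
$|I|$. Every member of $X'$ therefore lies in a finite maximal clique.

Fix a maximal clique $I$. The groups $\Phi_i$, for $i\in I$, normalize one
another. For $J\subseteq I$, put $\Phi_J=\prod_{j\in J}\Phi_j$ and
$E_J=\prod_{j\in J}E_j$.

\begin{lemma}\label{lem:active}
Let $\mathbf E$ be active.
\begin{enumerate}
\item Up to conjugation by $H$, the family $\mathbf E$ lists the groups $H_e$
 for all edges $e$ of a maximal clique $\sigma$ of $\Gamma$. Its stabilizer
 in $H$ is then $H_\sigma$. Two active families with the same type at each
 index are $H$-conjugate.
\item For $i\in I$ and nonempty $J\subseteq I$, the group $E_i\cap E_J$ is
 infinite if and only if $\Phi_i\cap\Phi_J$ is infinite.
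\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $E\in X$ commutes with all $E_i$ and differs from them. Choose
$\Sigma$ with $q(E,\Sigma)q(\mathbf E)\neq0$. Then
$q(E,\Sigma)q(E_i,i)\neq0$ for every $i$, so $\Sigma$ enlarges the clique
$I$. This is impossible. Part (i) now follows from Lemma~\ref{lem:cliques}
and (P2), since $\bigcap_{x\in\sigma}\st(x)=\sigma$.

The projection $q(\mathbf E)$ commutes with $E_I\times\Phi_I$. By
Lemma~\ref{lem:Phi} and repeated use of Lemma~\ref{lem:join} on both sides,
$q(\mathbf E)\leq q(E_J,\Phi_J)$. Corollary~\ref{cor:q}(iii) gives
$q(\mathbf E)\leq q(E_i\cap E_J,\Phi_i\cap\Phi_J)$, and
Corollary~\ref{cor:q}(i) proves (ii).
\end{proof}

Fix an active family $\mathbf E$ in the standard form of
Lemma~\ref{lem:active}(i), and use it to identify $I$ with the set of edges
of $\sigma$. Note that $|\sigma|\geq3$. Put
\[
 D=H_\sigma\cong\Z^{|\sigma|-1},\qquad z=q(\mathbf E),\qquad
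 \pi=\sum_{h\in H/D}hzh^{-1}.
\]

\begin{lemma}\label{lem:determined}
Let $e=\{x,y\}\subseteq\sigma$, and let $J$ be the set of edges of
$\sigma\setminus\{x\}$. Then $\Phi_e\cap\Phi_J$ is finite, and
$\pi=\pi_e^e\prod_{f\in J}\pi_f^f$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:active}(ii), since
$H_e\cap H_{\sigma\setminus\{x\}}=1$.

The product in the second assertion is the sum of $q(\mathbf E')$ over the
active families whose types agree with those of $\mathbf E$ on $J\cup\{e\}$.
For distinct indices $i,j,k$, the types of $E'_i,E'_j,E'_k$ form a triangle
exactly when $E'_i\cap E'_jE'_k$ is infinite. By Lemma~\ref{lem:active}(ii),
this condition does not depend on the active family. Any remaining index
$\{x,y'\}$ forms a triangle with $e$ and $\{y,y'\}\in J$, and two edges of a
triangle determine the third. So all types of $\mathbf E'$ and $\mathbf E$
agree. The sum thus runs over the $H$-orbit of $\mathbf E$.
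\end{proof}

\subsection{The multiplicity function}

By~\eqref{eq:induction},
\begin{equation}\label{eq:mass}
 \Tr_D(z)=\Tr_H(\pi)\leq\Tr_H(1)=t\leq1.
\end{equation}
Let $m:\widehat D\to\{0,1,2,\dots\}$ be the spectral multiplicity function of
the representation of $D$ on $z\cH$, with respect to Haar probability
measure. It is integrable, and
\[
 \varphi(g):=\Tr_D(gz)=\int_{\widehat D}\zeta(g)\,m(\zeta)\,d\zeta
 \qquad(g\in D).
\]
In particular, $\varphi\in c_0(D)$.

\begin{proposition}\label{prop:support}
The function $\varphi$ has finite support.
\end{proposition}

\begin{proof}
Fix $x\in\sigma$. It suffices to bound the exponent of $x$ on the support of
$\varphi$. Put $D_0=H_{\sigma\setminus\{x\}}$, and for
$y\in\sigma\setminus\{x\}$ define $\varphi_n^y\in c_0(D_0)$ by
\[
 \varphi_n^y(g)=\varphi\bigl((xy^{-1})^ng\bigr).
\]

We claim that the functions $\varphi_n^y$, for $n\in\Z$, span a
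finite-dimensional space. Take $e$ and $J$ as in Lemma~\ref{lem:determined}.
Replacing $n$ by $-n$ if necessary, assume for this claim that
$d_e=xy^{-1}$. Write each $g\in D_0$ as $\prod_{f\in J}d_f^{n_f}$, and put
\[
 a_n=U_e^n\pi_e^e\in\Phi_e'',\qquad
 b_g=\prod_{f\in J}U_f^{n_f}\pi_f^f\in\Phi_J''.
\]
On the range of $hzh^{-1}$, the unitary $U_i$ acts as $hd_ih^{-1}$ for every
$i\in I$. So Lemma~\ref{lem:determined} gives
$a_nb_g=\sum_{h\in H/D}h(d_e^ngz)h^{-1}$. The trace $\Tr_H$ is $t$ times the
canonical trace of the factor $\Lambda''$. By~\eqref{eq:induction} and
linearity,
\[
 \varphi_n^y(g)=\Tr_H(a_nb_g)
 =t\sum_{s\in\Phi_e\cap\Phi_J}\widehat a_n(s)\,\widehat b_g(s^{-1}).
\]
Since $\Phi_e\cap\Phi_J$ is finite, the claim follows.

The unit sphere of a finite-dimensional subspace of $c_0(D_0)$ is compact.
Hence there is a finite set $F_y\subseteq D_0$ such that every nonzero
$\varphi_n^y$ attains its maximum modulus only at points of $F_y$.

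Choose distinct $y,y'\in\sigma\setminus\{x\}$. The triangle
relation~\eqref{eq:triangle} gives
\[
 \varphi_n^{y'}(g)=\varphi_n^y\bigl((yy'^{-1})^ng\bigr).
\]
If $\varphi_n^y\neq0$, it follows that $(yy'^{-1})^nF_{y'}$ meets $F_y$. This
happens for only finitely many $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
By Proposition~\ref{prop:support}, $m$ agrees almost everywhere with a
trigonometric polynomial. This polynomial is integer-valued on the connected
torus $\widehat D$, so it is constant. Since $z\neq0$, we obtain
$\Tr_D(z)\geq1$. Equality therefore holds throughout~\eqref{eq:mass}, which
gives $t=1$ and $\pi=1$. As $\pi\leq\pi_e^e$ for every $e\in I$, and the
maximal clique $I$ was arbitrary, the theorem follows.
\end{proof}

\section{Reconstruction of the group}\label{sec:global}

We now know that $p=1$ and $\cH=L^2(M)$. Types on $X'$ are
$\Lambda$-invariant, and $q(E,\Sigma)=0$ unless $E$ and $\Sigma$ have the
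same type.

\subsection{Components remote from a vertex}

For $x\in V$, let $X_x\subseteq X$ and $X'_x\subseteq X'$ be the subgraphs
induced on the members whose type is remote from $x$.

\begin{lemma}\label{lem:components}
The groups $H_e$ with $e$ remote from $x$ lie in one component $C_x$ of
$X_x$. Every component is a translate $gC_x$ with $g\in A$, and the
stabilizer of $C_x$ in $A$ is $A_{V\setminus\{x\}}$.
\end{lemma}

\begin{proof}
The remote edges are the edges containing a vertex $y\notin\st(x)$. Those at
a fixed $y$ give groups in one component, because $\lk(y)$ is connected. This
component does not depend on $y$, because $V\setminus\st(x)$ is connected.
Every member of $X_x$ is conjugate to one of these groups.

If $e$ is remote from $x$, then (P2) shows that the normalizer of $H_e$ in
$A$ lies in $A_{V\setminus\{x\}}$. Thus
\begin{equation}\label{eq:coset}
 gH_eg^{-1}\longmapsto gA_{V\setminus\{x\}}
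\end{equation}
is a well-defined equivariant map on $X_x$. It is constant on components by
Lemma~\ref{lem:cliques}, so the stabilizer of $C_x$ lies in
$A_{V\setminus\{x\}}$. Conversely, by Lemma~\ref{lem:taut}(ii), each vertex
$y\neq x$ lies on a remote edge $e$. It centralizes $H_e$ and hence
stabilizes $C_x$.
\end{proof}

\begin{lemma}\label{lem:Q}
For components $C$ of $X_x$ and $C'$ of $X'_x$, there is a projection
$Q_x(C,C')$ such that
\[
 Q_x(C,C')=\sum_{\Sigma\in C'}q(E_0,\Sigma)=\sum_{E\in C}q(E,\Sigma_0)
 \qquad\text{for all }E_0\in C,\ \Sigma_0\in C'.
\]
These projections are $H\times\Lambda$-equivariant, and their rows and
columns are partitions of unity.
\end{lemma}

\begin{proof}
For fixed $E_0$, the first sums form a partition of unity indexed by $C'$. If
$E_0\sim E_1$, then parts of the two partitions with different indices are
orthogonal, by Proposition~\ref{prop:adjacency}. So the partitions coincide,
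and the first sum is independent of $E_0\in C$. It therefore equals the
supremum of all $q(E,\Sigma)$ with $E\in C$ and $\Sigma\in C'$. The same
argument applies to the second sum.
\end{proof}

\subsection{The conjugating unitary}

\begin{proposition}\label{prop:unitary}
There are a unitary $w\in M$ and subgroups $\Lambda_S\leq\Lambda$ such that
$wL(\Lambda_S)w^*=L(H_S)$ for every $S\subseteq V$.
\end{proposition}

\begin{proof}
Given $x,x'\in V$, choose an edge $e$ remote from both. The rows
$Q_x(C_x,\cdot)$ and $Q_{x'}(C_{x'},\cdot)$ are coarsenings of the partition
$q(H_e,\cdot)$, so they commute. We can therefore choose components $C'_x$,
for $x\in V$, with
\[
 \prod_{x\in V}Q_x(C_x,C'_x)\neq0.
\]
The same description shows that any two of them, $C'_x$ and $C'_{x'}$, have a
common member $\Sigma$. The columns $Q_x(\cdot,C'_x)$ and
$Q_{x'}(\cdot,C'_{x'})$ are then coarsenings of $q(\cdot,\Sigma)$, so they
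commute too.

If $Q_x(gC_x,C'_x)Q_{x'}(g'C_{x'},C'_{x'})\neq0$, then $gC_x$ and $g'C_{x'}$
contain a common edge group. By~\eqref{eq:coset}, the cosets
$gA_{V\setminus\{x\}}$ and $g'A_{V\setminus\{x'\}}$ meet. By (P3), a nonzero
product of one entry from each of our $|V|$ columns thus determines a common
point of the corresponding cosets. This point is unique, since
$\bigcap_xA_{V\setminus\{x\}}=1$. Hence the projections
\[
 z_g=\prod_{x\in V}Q_x(gC_x,C'_x)\qquad(g\in A)
\]
form a partition of unity. They satisfy $z_1\neq0$ and $hz_gh^{-1}=z_{hg}$
for $h\in H$. By~\eqref{eq:induction},
\[
 1\leq\operatorname{rank}z_1=\Tr_H\Bigl(\sum_{h\in H}z_h\Bigr)\leq1.
\]
So $z_1$ has rank one, and $z_g=0$ for $g\notin H$.

Let $w$ be a unit vector in the range of $z_1$. The vectors $u_hw$ are
orthonormal, so $ww^*=1$ in $L^1(M)$. Thus $w$ is a unitary in $M$, and the
vectors $s\cdot w=wv_s^*$ also form an orthonormal basis of $\cH$.

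Let $\Lambda_S$ be the group of those $s$ that stabilize $C'_x$ for every
$x\notin S$. We compute the range of $\prod_{x\notin S}Q_x(C_x,C'_x)$ in two
ways. This projection equals $\sum_{g\in A_S}z_g$, so its range is the closed
span of the $u_hw$ with $h\in H_S$. On the other hand, $s\cdot w$ lies in the
range of $Q_x(C_x,sC'_x)$ for every $x$. It therefore belongs to our range if
$s\in\Lambda_S$, and is orthogonal to it otherwise. Hence
$L^2(L(H_S))w=wL^2(L(\Lambda_S))$, as required.
\end{proof}

\subsection{Completion of the superrigidity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have seen that $p=1$. Replace $v_s$ by $wv_sw^*$, so that
$L(\Lambda_S)=L(H_S)$ for all $S$. Let $e=\{x,y'\}$ be an edge, and complete
it to a triangle $S=\{x,y,y'\}$. The algebra $L(\Lambda_S)$ is abelian and is
generated by $L(\Lambda_{\{x,y\}})$ and $L(\Lambda_{\{y,y'\}})$. Hence
$\Lambda_S=\Lambda_{\{x,y\}}\Lambda_{\{y,y'\}}$.

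Let $s\in\Lambda_e$, write $s=s_1s_2$ accordingly, and expand
\[
 v_{s_1}=\sum_k\alpha_k\,u_{(xy^{-1})^k},\qquad
 v_{s_2}=\sum_n\beta_n\,u_{(yy'^{-1})^n}.
\]
The products $(xy^{-1})^k(yy'^{-1})^n$ are distinct, and they belong to $H_e$
only for $k=n$. Since $v_s\in L(H_e)$, we get $\alpha_k\beta_n=0$ for all
$k\neq n$. Both expansions therefore have a single term, and $v_s\in\T u_h$
for some $h\in H_e$. The $v_s$ with $s\in\Lambda_e$ form a basis of
$\ell^2(H_e)$, so every $h\in H_e$ occurs.

Let $\Lambda_1$ be the subgroup of those $s$ for which
$v_s=\gamma(s)u_{\delta(s)}$ with $\gamma(s)\in\T$ and $\delta(s)\in H$. Then
$\gamma$ is a character and $\delta$ is an injective homomorphism. The image
of $\delta$ contains every $d_e$, so it is $H$. The $v_s$ with
$s\in\Lambda_1$ thus already form an orthonormal basis of $L^2(M)$, which
forces $\Lambda_1=\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symmetry}]
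Apply Theorem~\ref{thm:main} with $\Lambda=H$. The fundamental group meets
$(0,1]$ only in $1$, so it is trivial. Every automorphism of $M$ is, up to an
inner one, of the form $u_h\mapsto\gamma(h)u_{\delta(h)}$. Suppose that this
automorphism is conjugation by a unitary $w$. For $g$ in the Fourier support
of $w$, the set $\{\delta(h)gh^{-1}:h\in H\}$ is finite. If $g'$ is another
element of the support, then $g^{-1}g'$ has finite conjugacy class, so
$g'=g$. Hence $w\in\T u_g$, the automorphism $\delta$ is inner, and
$\gamma=1$.
\end{proof}

\section{Generic graphs, manifolds, and finiteness}\label{sec:examples}

\subsection{An extension criterion}

Let $\Theta$ be a finite connected graph, and let $f:V\to V(\Theta)$ be a
map. Call two vertices of $\Gamma$ \emph{close} if their images are equal or
adjacent.

\begin{lemma}\label{lem:extension}
Suppose that adjacent vertices of $\Gamma$ are close, and that the following
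condition holds.
\begin{enumerate}[label=\textup{(E)}]
\item For every $\ell\in V(\Theta)$ and all disjoint $S,S'\subseteq V$ with
 $|S|+|S'|\leq3$ and $f(S)\subseteq\st(\ell)$, some vertex of
 $f^{-1}(\ell)\setminus(S\cup S')$ is adjacent to all of $S$ and to none of
 $S'$.
\end{enumerate}
Then $\Gamma$ is taut.
\end{lemma}

\begin{proof}
Every fiber has at least four vertices, and close vertices have a common
neighbor. So $\Gamma$ is connected.

Let $e$ be an edge, let $x\notin e$, and let $\ell\in f(e)$. Choose $a$ over
$\ell$ by (E) for $(e,\{x\})$, and then $b$ over $\ell$ by (E) for
$(e,\{a\})$. The common link $\lk(a)\cap\lk(b)$ contains $e$ but not $x$. By
(E) for $(\{a,b\},\{a'\})$, it lies in no $\lk(a')$ with $a'\notin\{a,b\}$.
It is therefore maximal, which proves (T1).

Any two vertices of $\lk(x)$ have a common neighbor in $\lk(x)$. Every fiber
meets $V\setminus\st(x)$, and any two close vertices of this set have a
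common neighbor in it. This proves (T2).
\end{proof}

\subsection{The three families}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
(i) Take $\Theta$ to be a point. For a uniformly random graph on $n$
vertices, (E) fails with probability $O(n^3(7/8)^{n-3})$.

(ii) Let $d\geq2$ be the dimension. As there is no induced four-cycle, every
common link is a clique, and it has at most $d$ vertices. Each
$(d-1)$-simplex lies in two $d$-simplices, whose remaining vertices are
nonadjacent by flagness. So each $(d-1)$-simplex is a maximal common link. An
edge lies in a $d$-simplex and is an intersection of facets of that simplex.
This proves (T1).

Vertex links have the homology of $S^{d-1}$, so they are connected. A closed
vertex star is a contractible full subcomplex. Its complement is connected by
Poincar\'e--Lefschetz duality with $\Z/2\Z$ coefficients, and deformation
retracts onto the subcomplex spanned by the remaining vertices. This proves
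(T2).

(iii) After barycentric subdivision, the given complex is the flag complex of
a connected graph $\Theta$. Let the fiber over $\ell\in V(\Theta)$ be
$Y_\ell\sqcup Z_\ell$, where $|Y_\ell|=n$ and $|Z_\ell|=n^4$. Join two close
vertices if both lie in $\bigcup_\ell Z_\ell$. Join each other pair of close
vertices independently with probability $1/2$. As $n\to\infty$, the following
hold with probability tending to $1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Condition (E) holds with the required vertex in $Y_\ell$. There are
 $O(n^{12})$ instances, each failing with probability at most $(7/8)^{n-3}$.
\item Every clique in $\bigcup_\ell Y_\ell$ has at most $3\log_2n$ vertices.
 The expected number of cliques of size $k$ is at most
 $(n|V(\Theta)|)^k2^{-k(k-1)/2}$.
\item Every set of at most $3\log_2n$ vertices of
 $\bigcup_{\ell'\in\st(\ell)}Y_{\ell'}$ has a common neighbor in $Z_\ell$.
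 There are $\exp(O(\log^2n))$ instances, each failing with probability at
 most $(1-n^{-3})^{n^4}\leq\exp(-n)$.
\item Some $Y_\ell$ contains an induced copy of the prescribed graph.
\end{enumerate}

Fix such a graph $\Gamma$. It is taut by Lemma~\ref{lem:extension}, and $f$
is a simplicial map of flag complexes. Let $\rho$ be a simplex of the target,
and choose $\ell\in\rho$. By (b) and (c), the subcomplex $f^{-1}(\rho)$ is
covered by the stars, taken in this subcomplex, of the vertices of $Z_\ell$.
Since $Z_\ell$ is a clique, every intersection of these stars is a cone. The
nerve theorem shows that $f^{-1}(\rho)$ is contractible. By Quillen's fiber
lemma, $f$ is a homotopy equivalence; see
\cite[Theorems~10.5 and~10.6]{Bjorner} for both results.
\end{proof}

\subsection{Finiteness properties and retracts}

\begin{proof}[Proof of Corollary~\ref{cor:finiteness}]
By~\cite{BB}, the group $H_\Gamma$ is of type $F_n$ if and only if the flag
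complex is $(n-1)$-connected. It is of type $FP$ if that complex is acyclic,
and of type $F$ if it is contractible. Apply Theorems~\ref{thm:main}
and~\ref{thm:examples}(iii) to a point, to $S^n$, and to a finite acyclic
complex that is not simply connected.

For the last assertion, let $\Upsilon$ be a finite graph. Choose a taut graph
$\Gamma$ with contractible flag complex that contains the cone on $\Upsilon$,
with apex $c$, as an induced subgraph. The assignment $x\mapsto xc^{-1}$
defines a homomorphism $A_\Upsilon\to H_\Gamma$. Killing all vertices outside
$\Upsilon$ gives a left inverse.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} Y.~Antol\'in and A.~Minasyan, \emph{Tits alternatives for graph
products}, J. Reine Angew. Math. \textbf{704} (2015).

\bibitem{BV} M.~Berbec and S.~Vaes, \emph{W$^*$-superrigidity for group von
Neumann algebras of left-right wreath products}, Proc. Lond. Math. Soc.
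\textbf{108} (2014).

\bibitem{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness
properties of groups}, Invent. Math. \textbf{129} (1997).

\bibitem{Bjorner} A.~Bj\"orner, \emph{Topological methods}, in Handbook of
Combinatorics, Elsevier, 1995.

\bibitem{BO} N.~Brown and N.~Ozawa, \emph{C$^*$-algebras and
finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc.,
2008.

\bibitem{CF} M.~Caspers and P.~Fima, \emph{Graph products of operator
algebras}, J. Noncommut. Geom. \textbf{11} (2017).

\bibitem{CDD} I.~Chifan, M.~Davis, and D.~Drimbe, \emph{Rigidity for von
Neumann algebras of graph product groups II. Superrigidity results}, J. Inst.
Math. Jussieu \textbf{24} (2025).

\bibitem{CFS} I.~Chifan, Z.~Flood, and Y.~Suzuki, \emph{W$^*$-superrigidity
of mapping class groups of closed surfaces and central quotients of braid
groups}, arXiv:2612.44444.

\bibitem{CI} I.~Chifan and A.~Ioana, \emph{Amalgamated free product rigidity
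for group von Neumann algebras}, Adv. Math. \textbf{329} (2018).

\bibitem{CIOS} I.~Chifan, A.~Ioana, D.~Osin, and B.~Sun, \emph{Wreath-like
products of groups and their von Neumann algebras I: W$^*$-superrigidity},
Ann. of Math. \textbf{198} (2023).

\bibitem{Connes} A.~Connes, \emph{Classification of injective factors}, Ann.
of Math. \textbf{104} (1976).

\bibitem{DL} W.~Dicks and I.~Leary, \emph{Presentations for subgroups of
Artin groups}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem{DHI} D.~Drimbe, D.~Hoff, and A.~Ioana, \emph{Prime II$_1$ factors
arising from irreducible lattices in products of rank one simple Lie groups},
J. Reine Angew. Math. \textbf{757} (2019).

\bibitem{GH} E.~Guentner and N.~Higson, \emph{Weak amenability of
CAT(0)-cubical groups}, Geom. Dedicata \textbf{148} (2010).

\bibitem{Haagerup} U.~Haagerup, \emph{Injectivity and decomposition of
completely bounded maps}, in Lecture Notes in Math. 1132, Springer, 1985.

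\bibitem{HH} C.~Horbez and J.~Huang, \emph{Measure equivalence classification
of transvection-free right-angled Artin groups}, arXiv:2010.03613.

\bibitem{HI} C.~Horbez and A.~Ioana, \emph{Rigidity for graph product von
Neumann algebras}, arXiv:2508.03662.

\bibitem{Hoshino} T.~Hoshino, \emph{Relative bi-exactness and structural
results for graph-wreath product von Neumann algebras}, arXiv:2601.18185.

\bibitem{HPV} C.~Houdayer, S.~Popa, and S.~Vaes, \emph{A class of groups for
which every action is W$^*$-superrigid}, Groups Geom. Dyn. \textbf{7} (2013).

\bibitem{HW} T.~Hsu and D.~Wise, \emph{On linear and residual properties of
graph products}, Michigan Math. J. \textbf{46} (1999).

\bibitem{Ioana} A.~Ioana, \emph{Uniqueness of the group measure space
decomposition for Popa's $\mathcal{HT}$ factors}, Geom. Funct. Anal.
\textbf{22} (2012).

\bibitem{IPV} A.~Ioana, S.~Popa, and S.~Vaes, \emph{A class of superrigid
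group von Neumann algebras}, Ann. of Math. \textbf{178} (2013).

\bibitem{Kida} Y.~Kida, \emph{Measure equivalence rigidity of the mapping
class group}, Ann. of Math. \textbf{171} (2010).

\bibitem{Lei} J.~Lei, \emph{Automorphisms of Bestvina--Brady groups: IA
rigidity, arithmetic commensurability, and finiteness}, arXiv:2607.23380.

\bibitem{NR} G.~Niblo and L.~Reeves, \emph{Groups acting on CAT(0) cube
complexes}, Geom. Topol. \textbf{1} (1997).

\bibitem{Oyakawa} K.~Oyakawa, \emph{Infinite graph product of groups II:
Analytic properties}, arXiv:2412.18313.

\bibitem{Popa} S.~Popa, \emph{Strong rigidity of II$_1$ factors arising from
malleable actions of $w$-rigid groups, I}, Invent. Math. \textbf{165} (2006).

\bibitem{PV} S.~Popa and S.~Vaes, \emph{Unique Cartan decomposition for
II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine
Angew. Math. \textbf{694} (2014).

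\bibitem{Servatius} H.~Servatius, \emph{Automorphisms of graph groups}, J.
Algebra \textbf{126} (1989).

\bibitem{Vaes} S.~Vaes, \emph{Explicit computations of all finite index
bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{41} (2008).

\end{thebibliography}

\end{document}
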